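\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bF}{\mathbf F}
\newcommand{\by}{\mathbf y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{Truncated periods, Frobenius,\\ and Ramanujan-type supercongruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

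\begin{abstract}
We prove Zudilin's conjecture that truncations of Ramanujan's series for $1/\pi$ satisfy supercongruences modulo $p^3$. The proof covers every series of hypergeometric or Almkvist--Zudilin type that arises from complex multiplication. It treats inert and split primes alike and gives the conjectured extension modulo $p^{3s}$. It rests on a general theorem: for the fifteen sporadic Ap\'ery-like sequences, and for hypergeometric series of any order, the full Frobenius matrix carries the $N$th truncation of the period to the $pN$th, to high $p$-adic precision. This theorem also gives the supercongruences modulo $p^{3s}$ and $p^{5s}$ that Roberts and Rodriguez Villegas predicted from gaps in Hodge numbers, and Dwork congruences modulo $p^{2s}$ or $p^{3s}$ for all sporadic sequences.
\end{abstract}

\section{Introduction}

Straub \cite{Str} proved Lucas-type congruences modulo $p^2$ for the fifteen sporadic Ap\'ery-like sequences. He asked for an extension modulo $p^{2s}$ in the spirit of Dwork's congruences, and for general results explaining such supercongruences. We give such a result and apply it to conjectures about truncated sums.

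\subsection{The operators}

Put $\theta=t\,d/dt$. We consider the following operators $L$, of order $n$.
\begin{itemize}
\item[(Z)] $\theta^2-t(\mathsf a\theta^2+\mathsf a\theta+\mathsf b)+\mathsf c\,t^2(\theta+1)^2$, for Zagier's six triples $(\mathsf a,\mathsf b,\mathsf c)=(7,2,-8)$, $(9,3,27)$, $(10,3,9)$, $(11,3,-1)$, $(12,4,32)$, $(17,6,72)$.
\item[(AZ)] $\theta^3-t(2\theta+1)(\mathsf a\theta^2+\mathsf a\theta+\mathsf b)+t^2(\theta+1)(\mathsf c(\theta+1)^2+\mathsf d)$, with $\mathsf d=0$ and the six Almkvist--Zudilin triples $(7,3,81)$, $(9,3,-27)$, $(10,4,64)$, $(11,5,125)$, $(12,4,16)$, $(17,5,1)$.
\item[(Co)] The same operator for Cooper's quadruples $(13,4,-27,3)$, $(6,2,-64,4)$, $(14,6,192,-12)$.
\item[(Ra)] $\theta^3-\mathsf c\,t(\theta+\frac12)(\theta+\alpha)(\theta+1-\alpha)$, with $(\alpha,\mathsf c)=(\frac12,64)$, $(\frac13,108)$, $(\frac14,256)$, $(\frac16,1728)$.
\item[(Hy)] $\theta^n-t\prod_{i=1}^n(\theta+\alpha_i)$, with $n\ge2$, $\alpha_i\in\Q\cap(0,1)$ and $\prod_i(T-e^{2\pi\sqrt{-1}\alpha_i})\in\Z[T]$.
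\end{itemize}
The first three types give the fifteen sporadic sequences. We call the first four types \emph{modular}. They have a parametrization $t=t(\tau)$ by a modular function, recalled in \S\ref{sec:mod}, and we write $q=e^{2\pi i\tau}$.

A prime $p\ge5$ is \emph{good}, with the following exceptions. We exclude $p=5$ if $\mathsf a\in\{6,11\}$ and $p=7$ if $\mathsf a=13$. For (Hy) we require $p>n$ and $\alpha_i\in\Z_p$. Put
\[
\mu=2\ \text{ for (Co)},\qquad \mu=n\ \text{ otherwise}.
\]
Let $D(t)$ be the coefficient of $\theta^n$ in $L$, and let $R\subset\Z_p[[t]]$ be the $p$-adic completion of $\Z_p[t,1/D]$. Let $F=\sum_kA(k)t^k$ be the power series solution with $A(0)=1$, and let $F_N=\sum_{k<N}A(k)t^k$. For any function $y$ put $\by=(y,\theta y,\dots,\theta^{n-1}y)^T$. Let $W=W(\overline{\mathbb F}_p)$, with Frobenius $\sigma$, and fix an embedding $\overline\Q\subset\mathbb C_p$. All congruences are $p$-adic, so the modulus $(pN)^\mu$ is $p^{\mu s}$ when $v_p(N)=s-1$.

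\begin{theorem}\label{thm:main}
For every good $p$ there is a Frobenius matrix $\Phi\in\Mat_n(R)$ for $L$ (Definition~\ref{def:frob}) such that, for all $N\ge1$,
\[
\bF_{pN}(t)\equiv\Phi(t)\,\bF_N(t^p)\pmod{(pN)^\mu}.
\]
For {\rm(Ra)} and {\rm(Hy)} the congruence holds modulo $(pN)^nA(N)$.
\end{theorem}

The matrix $\Phi$ is the classical Frobenius structure, and the congruence is the new part. Dwork's congruences \cite{Dw,BV2} relate truncations to the unit-root part of $\Phi$, modulo $pN$. Theorem~\ref{thm:main} uses all of $\Phi$, raises the modulus to the power $\mu$, and needs no ordinarity. Every eigenvector of Frobenius at a special point then gives a supercongruence.

\subsection{Ramanujan-type supercongruences}

Let $L$ be modular of order $3$, and put $f(\tau)=F(t(\tau))$. Let $\tau_0$ be imaginary quadratic, with $z=t(\tau_0)\ne\infty$ and $D(z)\ne0$. With $'=d/d\tau$, the number
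\begin{equation}\label{eq:lambda}
\lambda=-\frac{t(\tau_0)}{t'(\tau_0)}\Big(\frac{f'(\tau_0)}{f(\tau_0)}+\frac2{\tau_0-\bar\tau_0}\Big)
\end{equation}
is algebraic. Choose an algebraic $b\ne0$ and put
\[
a=\lambda b,\qquad \delta=\frac{b}{2\operatorname{Im}(\tau_0)\sqrt{D(z)}},\qquad S_N=\sum_{k<N}(a+bk)A(k)z^k.
\]
When $\tau_0$ lies in the region around $i\infty$ where the series converges, $S_N\to\delta/\pi$. This construction gives the series of Ramanujan, the Borweins, the Chudnovskys and Sato; see \cite{CC,Coo}. We do not need convergence.

\begin{theorem}\label{thm:ram}
Let $p$ be good and suppose that $z,a,b\in W$. If $D(z)$ is not a unit, suppose also that $b^2/D(z)\in W$ and $i\delta\in W[1/p]$; these conditions are automatic otherwise. Then for all $N\ge1$
\[
S_{pN}\equiv\varepsilon\,p\,S_N^{\,\sigma}\pmod{(pN)^\mu},\qquad \varepsilon=\frac{i\delta}{(i\delta)^\sigma}.
\]
For {\rm(Ra)} this holds modulo $(pN)^3A(N)$. In particular, suppose that $L$ is of type {\rm(Ra)} or {\rm(AZ)}, that $z,a,b\in\Q$, and that $\delta\in\Q\sqrt d$ with $d$ a squarefree integer. Then
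\[
S_p\equiv a\Big(\frac{-d}p\Big)p\pmod{p^3},\qquad S_{p^s}\equiv\Big(\frac{-d}p\Big)p\,S_{p^{s-1}}\pmod{p^{3s}}.
\]
\end{theorem}

For example, the series of Ramanujan and of the Chudnovskys give
\begin{align*}
\sum_{k<p}\frac{(4k)!}{k!^4}\,\frac{1103+26390k}{396^{4k}}&\equiv1103\Big(\frac{-2}p\Big)p\pmod{p^3},\\
\sum_{k<p}\frac{(6k)!}{(3k)!\,k!^3}\,\frac{13591409+545140134k}{(-640320)^{3k}}&\equiv13591409\Big(\frac{-10005}p\Big)p\pmod{p^3},
\end{align*}
for every prime not dividing $396$, respectively $640320$.

Van Hamme \cite{vH} conjectured the first congruences of this kind. Zudilin \cite{Zud} conjectured the general pattern modulo $p^3$, and Guillera \cite{Gui} its analogue for algebraic series. Extensions modulo $p^{3s}$ were conjectured by Swisher \cite{Sw} and Z.-W.~Sun \cite{Sun}. Particular series have been settled by WZ pairs, hypergeometric identities and $q$-analogues; see \cite{Zud,Sw,GZ}.

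The best general results known to me are the following. Chisholm, Deines, Long, Nebe and Swisher \cite{CDLNS} proved the case $N=1$ modulo $p^2$ for (Ra). Beukers \cite{Beu} proved the case $N=1$ modulo $p^3$ for primes that split in $\Q(\tau_0)$ and are represented by suitable quadratic forms. He left the inert primes open, both for this problem and for the next.

\begin{theorem}\label{thm:cm}
Let $L$ be modular, $p$ good and $\tau_0$ imaginary quadratic. Suppose that $z=t(\tau_0)\in\Z_p$ and $D(z)\in\Z_p^\times$. Then $p$ is unramified in $\Q(\tau_0)$. If $p$ splits, there is $\gamma\in\Z_p^\times$ with $F_{pN}(z)\equiv\gamma F_N(z)\pmod{(pN)^\mu}$ for all $N$. If $p$ is inert, then for all $N$
\[
F_{pN}(z)\equiv0\pmod{p^{n-1}},\qquad F_{p^2N}(z)\equiv(-p)^{n-1}F_N(z)\pmod{p^{n-1}(pN)^\mu}.
\]
\end{theorem}

\subsection{Hodge gaps and Dwork congruences}

Roberts and Rodriguez Villegas \cite{RRV} conjectured that a gap of length $r$ in the Hodge numbers of a hypergeometric submotive makes the quotients $F_{p^s}/F_{p^{s-1}}$ approximate their limit, Dwork's unit root, modulo $p^{rs}$. Their two motivating cases are the following.

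\begin{theorem}\label{thm:rrv}
Let $L$ be of type {\rm(Hy)}. Suppose that $n=4$ (the fourteen Calabi--Yau cases), or that $n=6$ and all $\alpha_i=\frac12$. If $p$ is good and $F_p(1)\in\Z_p^\times$, then $\gamma=\lim_sF_{p^{s}}(1)/F_{p^{s-1}}(1)$ satisfies
\[
F_{pN}(1)\equiv\gamma F_N(1)\pmod{(pN)^{n-1}}\qquad\text{for all }N\ge1.
\]
\end{theorem}

In \cite{RRV}, $\gamma$ is described as the unit root of the Hecke polynomial of a newform of weight $n$. In terms of that newform, the case $n=4$, $N=1$ is due to Long, Tu, Yui and Zudilin \cite{LTYZ}. The case $n=6$, $N=1$ is Mortenson's conjecture at ordinary primes, which Osburn, Straub and Zudilin \cite{OSZ} proved modulo $p^3$. Fu \cite{Fu} obtains related congruences modulo $p^{2s}$. Theorem~\ref{thm:gap} below proves the general gap principle for the Frobenius module of the differential equation.

Finally we return to Straub's question.

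\begin{theorem}\label{thm:exc}
Let $L$ be modular and $p$ good. Let $\tilde t\in\Z[[t]]$ be obtained from $t$ by the substitution $q\mapsto q^p$. Then for all $N\ge1$
\[
\frac{F(t)}{F(\tilde t)}\equiv\frac{F_{pN}(t)}{F_N(\tilde t)}\pmod{(pN)^\mu}.
\]
\end{theorem}

Beukers \cite{Beu} proved the case $N=1$ for most of these operators. His experiments indicate that the exponent $2$ cannot be raised for (Co). Beukers and Vlasenko \cite{BV3} conjectured such congruences with exponent $2$ for three other families, and Pineda Montoya \cite{PM1} proved their conjecture. A coefficientwise answer to Straub's question is given in \cite{PM2}; see Remark~\ref{rem:GL}.

\subsection{Method and scope}

The vector $\bF_N$ fails to be horizontal only in the last step of the Hodge filtration. Its image under Frobenius is therefore independent of the Frobenius lift, to high precision. Changing the lift near each singular point shows that this image is a polynomial of degree less than $pN$, and this identifies it.

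Viewing truncations as periods modulo $N$ is an idea taken from \cite{BV2}. Complex multiplication is used to diagonalize Frobenius in \cite{CDLNS}. The interpolation in Lemma~\ref{lem:G} goes back to Dwork and Morita, and versions of it appear in \cite{PM1,Zh}.

We do not treat series for $1/\pi^2$ or primes that are not good. We also do not prove the comparison between the Frobenius module of \S\ref{sec:gap} and the hypergeometric motive. Theorems~\ref{thm:rrv} and~\ref{thm:gap}, as stated, do not depend on it.

\section{A gluing lemma}\label{sec:glue}

\subsection{The differential system}

Let $e_0,\dots,e_{n-1}$ be the standard basis, $B$ the companion matrix of $L$, and $\nabla=\theta-B$. Then
\begin{equation}\label{eq:nabla}
\nabla\by=\frac{Ly}{D}\,e_{n-1}.
\end{equation}
Let $\Fil^j$ be the span of the $e_i$ with $i\ge j$. We have $\nabla\Fil^j\subset\Fil^{j-1}$.

For good $p$, the constant and leading coefficients of $D$ are units, and its zeros are simple modulo $p$. At a zero $\zeta\in W$ of $D$ we use the coordinate $x=t-\zeta$, and at $\infty$ we use $x=1/t$. At each of these points $\nabla$ has a fundamental matrix $Y$ over $\mathbb C_p((x^{1/e}))[\log x]$ for some $e$. We write $\ord$ for the least exponent of $x$ that occurs, ignoring logarithms.

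All our operators satisfy $L^*=(-1)^nL$, where the adjoint is defined by $\theta^*=-\theta$ and $t^*=t$. So the coefficient of $\theta^{n-1}$ is $\frac n2\theta D$, and the exponents at a zero of $D$ are $0,1,\dots,n-2$ and $\frac n2-1$. At $\infty$ the exponents are all $1$ for (Z) and (AZ), and are $\frac12,\alpha,1-\alpha$ for (Ra). For (Co) they are $1$ and $1\pm\kappa$, where $\kappa=\sqrt{-\mathsf d/\mathsf c}\in\{\frac13,\frac14\}$.

Put $Z=Y^{-1}e_{n-1}/D$. By \eqref{eq:nabla},
\begin{equation}\label{eq:Z}
\theta(Y^{-1}\by)=(Ly)\,Z\qquad\text{for all }y.
\end{equation}
Thus the entries of $Z$ are integrating factors for $L$. They are solutions of $L^*$, hence of $L$.

\begin{definition}\label{def:frob}
A \emph{Frobenius matrix} is a matrix $\Phi\in\Mat_n(R)$ such that
\begin{itemize}
\item[(F1)] $\theta\Phi=B\Phi-p\,\Phi B(t^p)$ and $\Phi(t)\bF(t^p)=\bF(t)$;
\item[(F2)] $\Phi e_j\equiv0\pmod{p^j}$ for $0\le j<n$.
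\end{itemize}
\end{definition}

\subsection{Changing the Frobenius lift}

Let $\cO$ be a $p$-adically complete torsion-free $\Z_p$-algebra. Let $z,z'\in\cO$ satisfy $zD(z)\in\cO^\times$ and $z'\equiv z^p\pmod p$. Put $h=\log(z'/z^p)\in p\cO$ and
\[
\Phi(z,z')=\Phi(z)\sum_{j\ge0}\frac{h^j}{j!}(\nabla^jI)(z^p).
\]
The sum is the Taylor series for parallel transport from $z'$ to $z^p$. By the formulas of Taylor and Leibniz,
\begin{equation}\label{eq:taylor}
\Phi(z,z')\,v(z')=\sum_{j\ge0}\frac{h^j}{j!}\,\Phi(z)\,(\nabla^jv)(z^p)\qquad(v\in R^n).
\end{equation}

\begin{lemma}\label{lem:lift}
The matrix $\Phi(z,z')$ satisfies {\rm(F2)}. If $c\in\Z_p$, $1\le k\le n$ and $\nabla v\in c\Fil^{k-1}$, then
\[
\Phi(z,z')v(z')\equiv\Phi(z)v(z^p)\pmod{p^kc}.
\]
\end{lemma}

\begin{proof}
We have $v_p(p^j/j!)\ge\min(j,p-1)\ge\min(j,n)$. Now use \eqref{eq:taylor} and (F2), noting that $\nabla^je_i\in\Fil^{i-j}$, and that $\nabla^jv\in c\Fil^{k-j}$ for $j\ge1$.
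\end{proof}

Let $c_N\in\Z_p$ generate the ideal of coefficients of $LF_N$. For (Co), let it generate the possibly larger ideal $(N^3A(N),NA(N-1))$ instead; see \eqref{eq:cooper}. For (Ra) and (Hy) we have $LF_N=-N^nA(N)t^N$, so $c_N=N^nA(N)$. We shall prove Theorem~\ref{thm:main} in the form
\begin{equation}\label{eq:strong}
\bF_{pN}(t)\equiv\Phi(t)\bF_N(t^p)\pmod{p^\mu c_N},\qquad p^\mu c_N\mid c_{pN}.
\end{equation}
The second assertion gives $N^\mu\mid c_N$ by induction on $v_p(N)$. Since $\nabla\bF_N\in c_N\Fil^{n-1}$, \eqref{eq:strong} and Lemma~\ref{lem:lift} imply
\begin{equation}\label{eq:any}
\bF_{pN}(z)\equiv\Phi(z,z')\,\bF_N(z')\pmod{p^\mu c_N}
\end{equation}
for all $\cO,z,z'$ as above.

\subsection{Gluing}

Write $W((x))=W[[x]][1/x]$, and let a hat denote $p$-adic completion. The matrices
\[
\Psi_\zeta=\Phi(\zeta+x,\ \zeta^\sigma+x^p)\quad(D(\zeta)=0),\qquad\Psi_\infty=\Phi(1/x)
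\]
have entries in $W((x))^\wedge$. We call $\Phi$ \emph{regular} if all their entries lie in $W((x))$. In that case the differential equation in (F1) gives
\begin{equation}\label{eq:PsiY}
\Psi_\zeta=Y_\zeta(x)\,C\,Y_{\zeta^\sigma}(x^p)^{-1}
\end{equation}
with a constant matrix $C$. Here $Y_\zeta$ is the fundamental matrix at $\zeta$, and we allow $\zeta=\zeta^\sigma=\infty$.

\begin{lemma}\label{lem:glue}
Let $L$ be modular, with a regular Frobenius matrix $\Phi$. Let $v\in\Z_p[t,1/D]^n$, $0\ne c\in\Z_p$ and $1\le k\le n$. Suppose that
\begin{enumerate}
\item[(i)] $v\equiv\bF\pmod{t^N}$;
\item[(ii)] $\nabla v\in c\Fil^{k-1}$;
\item[(iii)] $\ord Y^{-1}v\ge0$ at every zero of $D$, and $\ord Y^{-1}v\ge-N$ at $\infty$.
\end{enumerate}
Then $\Phi(t)v(t^p)\equiv\bF_{pN}$ and $LF_{pN}\equiv0$ modulo $p^kc$.
\end{lemma}

\begin{proof}
Put $w=\Phi(t)v(t^p)$, and let $g\in R$ be its first entry. By (F1), (F2) and (ii),
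\[
\nabla w=p\,\Phi(t)(\nabla v)(t^p)\equiv0\pmod{p^kc}.
\]
So $w\equiv\mathbf g$ and $Lg\equiv0$ modulo $p^kc$. By (i), $g\equiv F\pmod{t^{pN}}$. It therefore suffices to show that $g$ is congruent modulo $p^kc$ to a polynomial of degree less than $pN$.

Modulo $p^kc$, the function $g$ is a polynomial divided by a power of $D$. Let $D(\zeta)=0$. By Lemma~\ref{lem:lift}, the expansion of $g$ at $\zeta$ is congruent to the first entry $g_\zeta\in W((x))$ of $\Psi_\zeta\,v(\zeta^\sigma+x^p)$. By \eqref{eq:PsiY},
\[
g_\zeta=(\text{first row of }Y_\zeta)\cdot C\cdot(Y_{\zeta^\sigma}^{-1}v)(x^p).
\]
The first row consists of solutions of $L$, so it has order $\ge0$. By (iii), $g_\zeta\in W[[x]]$. Hence $g$ modulo $p^kc$ has no polar part at any zero of $D$, and by partial fractions it is a polynomial.

At $\infty$ the solutions of $L$ have positive order. The same formula then gives $\ord g>-pN$, which is the required degree bound.
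\end{proof}

\begin{proposition}\label{prop:strong}
If $L$ is modular and $\Phi$ is a regular Frobenius matrix, then \eqref{eq:strong} holds.
\end{proposition}

\begin{proof}
By \eqref{eq:Z}, $\theta(Y^{-1}\bF_N)=(LF_N)Z$. At a zero of $D$ we have $\ord Z\ge0$, so $\ord Y^{-1}\bF_N\ge0$.

Consider $\infty$. For (Z) and (AZ) we have $\deg LF_N\le N+1$ and $\ord Z\ge1$. For (Ra) we have $\deg LF_N=N$ and $\ord Z>0$. In these cases $\ord Y^{-1}\bF_N\ge-N$, and Lemma~\ref{lem:glue} applies with $v=\bF_N$, $c=c_N$, $k=n$.

For (Co) we have
\begin{equation}\label{eq:cooper}
LF_N=-N^3A(N)\,t^N+\mathsf c\,N(N^2-\kappa^2)A(N-1)\,t^{N+1}.
\end{equation}
Take $c=c_N$, $k=2$ and
\[
v=\bF_N-\beta\,t^{N+1}e_2/D,\qquad\beta=\mathsf c\,N(N-\kappa)A(N-1).
\]
Conditions (i) and (ii) hold. We have $Y^{-1}v=Y^{-1}\bF_N-\beta t^{N+1}Z$, which has order $\ge0$ at the zeros of $D$. At $\infty$ its entries are linear combinations of $1$ and the three series
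\[
\theta^{-1}(y_\rho\,LF_N)-\beta t^{N+1}y_\rho,
\]
where $y_\rho=t^{-\rho}(1+O(1/t))$ is the solution with exponent $\rho\in\{1-\kappa,1,1+\kappa\}$. The only possible term of order less than $-N$ is $t^{N+\kappa}$, for $\rho=1-\kappa$. It cancels by the choice of $\beta$. So (iii) holds.

By (F2), $\Phi v(t^p)\equiv\Phi\bF_N(t^p)\pmod{p^2c_N}$. Lemma~\ref{lem:glue} now gives the congruence in \eqref{eq:strong}, and also $p^2c_N\mid LF_{pN}$. Since $\mathsf c((pN)^2-\kappa^2)$ is a unit, \eqref{eq:cooper} gives $p^2c_N\mid c_{pN}$.
\end{proof}

\section{The Frobenius matrix of a modular operator}\label{sec:mod}

\subsection{Results quoted}

We use the known modular parametrizations: see \cite{Zag} for (Z), \cite{ASZ,CC} for (AZ) and (Ra), and \cite{Coo} for (Co).

\begin{itemize}
\item[(M)] There are an integer $M\ge5$ divisible by no good prime, a group $\Gamma\subset\mathrm{PGL}_2^+(\Q)$ containing $\Gamma_1(M)$ with finite index, and a Hauptmodul $t(\tau)\in q+q^2\Z[[q]]$ for $\Gamma$, with the following property. Near $i\infty$, the functions $f,\tau f,\dots,\tau^{n-1}f$, where $f=F(t(\tau))$, form a basis of solutions of $L$. If $n=2$, then $\Gamma\subset\mathrm{PSL}_2(\Q)$.
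\end{itemize}
To match signs with the references one may have to replace $\tau$ by $\tau+\frac12$. The group $\Gamma$ is the full stabilizer of $t$. That $t$ is a Hauptmodul for it also follows from the differential equation, since any two local inverses of $t$ differ by a M\"obius transformation. We write $q=q(t)\in t+t^2\Z[[t]]$ for the inverse series.

We also use standard facts about $H=H^1_{\mathrm{dR}}$ of an elliptic curve, with its Hodge line $\underline\omega$, its alternating pairing and its Gauss--Manin connection \cite{Ka1,Ka2,BO}.

\begin{itemize}
\item[(C1)] Over a $p$-adically complete torsion-free $W$-algebra with a Frobenius lift $\sigma$, the module $H$ has a $\sigma$-linear Frobenius $\phi$. It is horizontal, it commutes with endomorphisms of the curve, and it satisfies $\phi(\underline\omega)\subset pH$ and $\pr{\phi x}{\phi y}=p\pr xy^\sigma$. It is compatible with base change, a change of lift being given by the Taylor series of the connection.
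\item[(C2)] Over $W'=W[\sqrt p\,]$, the module $H$ is functorially isomorphic to $H^1_{\mathrm{cris}}\otimes W'$ of the special fibre. For two points in one residue disc of a family, the resulting identification is parallel transport.
\item[(C3)] For the Tate curve with parameter $q$, the module $H$ has a basis $\omega\in\underline\omega$, $\eta=(q\,d/dq)\omega$, with $\eta$ horizontal and $\pr\omega\eta=1$. One has $\phi\eta=\eta$ and $\phi\omega=p\omega+\log(q^\sigma/q^p)\,\eta$.
\end{itemize}

\subsection{Construction}

Let $Y_0$ be the fundamental matrix whose columns are the vectors $\by$ for $y=F(\log q)^j/j!$, $0\le j<n$. Put $\Delta=\operatorname{diag}(1,p,\dots,p^{n-1})$. Let $\tilde Y\in I+t\Mat_n(\Q[[t]])$ be obtained from $Y_0$ by setting $\log t=0$.

\begin{proposition}\label{prop:mod}
For modular $L$ and good $p$, the matrix
\begin{equation}\label{eq:Phi0}
Y_0(t)\,\Delta\,Y_0(t^p)^{-1}=\tilde Y(t)\,\Delta\,\tilde Y(t^p)^{-1}
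\end{equation}
is a regular Frobenius matrix.
\end{proposition}

With Proposition~\ref{prop:strong}, this proves Theorem~\ref{thm:main} for modular $L$.

\begin{proof}
\emph{Step 1: an \'etale cover.} Let $X$ be the smooth proper model of $X_1(M)$ over $W$, with $\mu_M$-level structure. Its fibres are geometrically irreducible. Put $U=\operatorname{Spec}W[t,1/(tD)]$.

At a nonsingular point of $L$, the ratio of solutions $\tau$ is meromorphic in $t$. So the cusps and elliptic points of $\Gamma$ lie over singular points. Conversely, at any other point of the upper half-plane the exponents have the form $\rho,\rho+1,\dots,\rho+n-1$, which happens at none of the singular points. Hence the zeros of $t$ are cusps, and its poles are cusps or elliptic points of $\Gamma$.

Elliptic points of $\Gamma$ are imaginary quadratic, so they have integral $j$-invariant, and their closures in $X$ avoid the cusps. Distinct cusps are disjoint in $X$. The $q$-expansion shows that the special fibre occurs in neither $\operatorname{div}(t)$ nor $\operatorname{div}(dt)$. So the zero and polar divisors of $t$ are disjoint, and $t\colon X\to\mathbb P^1_W$ is a finite morphism. On $X_U=t^{-1}(U)$ there are no cusps, and $\operatorname{div}(dt)$ has neither horizontal nor vertical components. Thus $X_U\to U$ is finite \'etale. Let $E$ be the universal elliptic curve over $X_U$.

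Identify $\underline\omega^2$ with $\Omega^1$ by the Kodaira--Spencer map, so that $\omega^2=dq/q$ on the Tate curve. Let $V\to X_U$ be the \'etale double cover, possibly split, obtained by extracting a square root
\[
\Omega\in\underline\omega^{\,n-1},\qquad\Omega^2=(dt/t)^{n-1}/D.
\]
The Wronskian $\det Y_0=F^n(\theta\log q)^{n(n-1)/2}$ equals $D^{-n/2}$. Therefore
\begin{equation}\label{eq:wr}
(dt/t)^{n-1}/D=F^2\,(dq/q)^{n-1},
\end{equation}
and $\Omega=\pm f\omega^{n-1}$ near $i\infty$. Since $\omega^{n-1}$ is a polynomial of degree $n-1$ in $\tau$ with horizontal coefficients, (M) gives $L\Omega=0$ on $V$. Here $\theta$ acts through the Gauss--Manin connection on $\cH=\Sym^{n-1}H$.

\emph{Step 2: Frobenius.} Give $\cH$ the perfect pairing with $\pr{x^{n-1}}{y^{n-1}}=\pr xy^{n-1}$. As the Kodaira--Spencer map is an isomorphism, $\Omega,\theta\Omega,\dots,\theta^{n-1}\Omega$ is a basis of $\cH$ adapted to the Hodge filtration, and
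\begin{equation}\label{eq:gram}
\pr\Omega{\theta^i\Omega}=0\quad(i<n-1),\qquad\pr\Omega{\theta^{n-1}\Omega}=(n-1)!/D.
\end{equation}
Give a section $s$ of $\cH$ the coordinates $\pr s{\theta^i\Omega}$, $0\le i<n$. In these coordinates the connection is $\nabla$ and the Hodge filtration is $\Fil^\bullet$.

The lift $t\mapsto t^p$ extends uniquely to the $p$-adic completion of $V$. Let $\Phi$ be the matrix of $\phi$ on $\cH$ for this lift. By (C1) it satisfies (F2) and the differential equation in (F1). Its entries lie in $\cO(V)^\wedge$.

\emph{Step 3: the singular points.} Let $x$ be the coordinate at $0$, at $\infty$, or at a zero of $D$. By Abhyankar's lemma \cite[XIII.5.3]{SGA}, the pullback of $V$ to $W((x))$ is a disjoint union of \emph{branches} $\operatorname{Spec}W((u))$, with $u^e=x$ and $p\nmid e$. Since $t$ is finite, each branch extends to a $W[[u]]$-point of $X$. So either $E$ extends to an elliptic curve over $W[[u]]$, or, after replacing $u$ by a square root, $E$ is a Tate curve with parameter $q_1\in u^mW[[u]]^\times$, $m>0$.

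Use the lift $u^\sigma=u^p$. By (C1) in the first case and (C3) in the second, $H$ has a basis over $W((u))$ in which $\phi$ has entries in $W[[u]]$. Hence the matrix of $\phi$ in our coordinates has entries in $W((u))$.

\emph{Step 4: descent.} A branch over $t=0$ belongs to a cusp $\gamma\infty$ with $\gamma\in\Gamma$. Write $\gamma=\gamma_0\gamma_1$, with $\gamma_0\in\mathrm{SL}_2(\Z)$ and $\gamma_1\tau=r\tau+r'$, where $r,r'\in\Q$ and $r>0$. If $n=2$, then $r$ is a square. It follows that $q_1$ is a root of unity times $q(t)^r$. So $\omega^2=r\,dq/q$ on this branch, and \eqref{eq:wr} gives $\Omega\in\Q^\times F(t)\,\omega^{n-1}$.

Put $(\log t)^\sigma=p\log t$. By (C3), the sections $\eta$ and $\omega-r(\log q)\eta$ are horizontal, and $\phi$ multiplies them by $1$ and $p$. The pairing of $\eta^{n-1-j}(\omega-r(\log q)\eta)^j$ with $\Omega$ lies in $\Q^\times F(\log q)^j$. Hence $\Phi\,Y_0(t^p)=Y_0(t)\Delta$ on every branch over $0$.

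So $\Phi$ has the same expansion \eqref{eq:Phi0} on all these branches. Its coefficients are rational and $p$-integral. Taking the trace from $V$ to $U$ shows that this expansion has entries in $\cO(U)^\wedge[1/p]\cap\Z_p[[t]]$. This ring is $R$, because $\cO(U)/p$ embeds in $\overline{\mathbb F}_p((t))$. Restriction to the branches over $0$ is injective on $\cO(V)^\wedge$, so $\Phi\in\Mat_n(R)$. The first column of $\Phi\,Y_0(t^p)=Y_0\Delta$ completes (F1).

By (C1), at any point of $V$ with values in a ring with Frobenius lift, and with $t$-coordinate $z$, the matrix of $\phi$ is $\Phi(z,z^\sigma)$. So Step~3 shows that $\Psi_\zeta$ and $\Psi_\infty$ have entries in $W((u))\cap W((x))^\wedge=W((x))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exc}]
We have $\tilde t\in t^p(1+pt\Z[[t]])$. Apply \eqref{eq:any} in $\Z_p((t))^\wedge$ with $z=t$ and $z'=\tilde t$. The Taylor series also converges $t$-adically, so $\Phi(t,\tilde t)=Y_0(t)\Delta Y_0(\tilde t)^{-1}$. Since $\log q(\tilde t)=p\log q(t)$, the first row of $Y_0(t)\Delta$ is $F(t)/F(\tilde t)$ times the first row of $Y_0(\tilde t)$. So the first row of $\Phi(t,\tilde t)$ is $(F(t)/F(\tilde t),0,\dots,0)$.
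\end{proof}

\begin{remark}\label{rem:GL}
Write $\tilde Y_{0j}=\sum_kA_j(k)t^k$. Then $A_0=A$, and $A_1$ is Straub's formal derivative $A'$. We have $\Phi\equiv\tilde Y\Delta\pmod{t^p}$. Comparing coefficients of $t^{pN+k}$ in $\bF-\bF_{pN}\equiv\Phi\cdot(\bF-\bF_N)(t^p)$ gives
\[
A(pN+k)\equiv A(N)\sum_{j<n}(pN)^jA_j(k)\pmod{(pN)^\mu}\qquad(0\le k<p).
\]
For good primes this recovers both main theorems of \cite{Str}, and the corresponding congruences of \cite{PM2}, without binomial sums.
\end{remark}

\section{Complex multiplication}

Let $s_N$ be the section of $\cH$ with coordinates $\bF_N$. At any point of $V$ with values in a ring with Frobenius lift, \eqref{eq:any} reads
\begin{equation}\label{eq:sN}
s_{pN}\equiv\phi(s_N)\pmod{p^\mu c_N}.
\end{equation}
Let $P$ be a point of the generic fibre of $V$ above $\tau_0$, and put $K=\Q(\tau_0)$. Suppose that $z=t(\tau_0)\in W$. Then $z$ is a unit, because $P$ has integral $j$-invariant and the zeros of $t$ are cusps.

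If $D(z)$ is a unit too, then $P\in V(W)$, since $V\to U$ is finite \'etale. The curve $E_P$ has good reduction and the residue field is algebraically closed. So Galois acts trivially on the $\ell$-adic Tate module, and all endomorphisms of $E_P$ are defined over $W$. Their action on $\underline\omega$ gives $K\subset W[1/p]$. Hence $p$ is unramified in $K$, and for $n=3$ we get $i\delta\in W[1/p]$.

\subsection{Proof of Theorem~\ref{thm:ram}}

At $P$ put $\xi=a\Omega+b\,\theta\Omega$, so that $S_N=\pr{s_N}\xi$. Identify $\Sym^2H$ with the trace-zero endomorphisms of $H$ by
\[
xy\longmapsto\big(w\mapsto\pr xw\,y+\pr yw\,x\big).
\]
Then $\phi$ acts on $\Sym^2H$ as $p$ times conjugation by $\phi$, and $\xi$ has eigenvalues $\pm\sqrt{-2\pr\xi\xi}$. We claim that
\begin{equation}\label{eq:xi}
\xi=\pm2i\delta\,[\tau_0-\bar\tau_0],
\end{equation}
where $[\tau_0-\bar\tau_0]$ is the action of $\tau_0-\bar\tau_0\in K=\operatorname{End}(E_P)\otimes\Q$ on $H$.

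This can be checked over $\mathbb C$. The eigenlines of $K$ are spanned by $\omega=\tau h_1+h_2$ and $\bar\omega=\bar\tau h_1+h_2$, for a suitable horizontal frame $h_1,h_2$. From $\Omega=\pm f\omega^2$ we get
\[
\frac{d\Omega}{d\tau}=\Big(\frac{f'}f+\frac2{\tau-\bar\tau}\Big)\Omega\mp\frac{2f}{\tau-\bar\tau}\,\omega\bar\omega.
\]
By \eqref{eq:lambda}, $\xi$ is therefore a multiple of $\omega\bar\omega$, hence of $[\tau_0-\bar\tau_0]$. By \eqref{eq:gram}, $\pr{\theta\Omega}{\theta\Omega}=-\pr\Omega{\theta^2\Omega}=-2/D$. So the eigenvalues of $\xi$ are $\pm2b/\sqrt{D(z)}$, that is, $\pm2i\delta(\tau_0-\bar\tau_0)$. This proves \eqref{eq:xi}.

\emph{Case 1: $D(z)$ is a unit.} Endomorphisms commute with $\phi$. So \eqref{eq:xi} gives $\phi(\xi/i\delta)=p\,\xi/i\delta$, that is, $\xi=\varepsilon p^{-1}\phi\xi$. By \eqref{eq:sN}, modulo $p^\mu c_N$,
\begin{equation}\label{eq:end}
S_{pN}=\pr{s_{pN}}\xi\equiv\pr{\phi s_N}\xi=\varepsilon p^{-1}\pr{\phi s_N}{\phi\xi}=\varepsilon\,p\,S_N^{\,\sigma}.
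\end{equation}

\emph{Case 2: $z\equiv\zeta\pmod p$ for a zero $\zeta$ of $D$.} The exponents at $\zeta$ are $0,\frac12,1$, so $\zeta$ is the image of an elliptic point of order $2$. As $\Gamma_1(M)$ is torsion-free, every branch of $X$ over $\zeta$ is given by $t=\zeta+u^2$. Since $X$ is normal and finite over $\mathbb P^1_W$, the ring $W[[u]]$ is a completed local ring of $X$. Over it $E$ is smooth, and $\Omega=dt/(t\sqrt D)$ is a unit multiple of $du$.

Put $\partial=d/du$. Then $\Omega,\partial\Omega,\partial^2\Omega$ is a basis of $\cH$ over $W[[u]]$. We have $\pr{s_N}{\partial^j\Omega}=\partial^jF_N$ for $j\le2$, so $s_N$ is defined over $W[[u]]$. By \eqref{eq:nabla} and \eqref{eq:gram},
\begin{equation}\label{eq:ds}
\partial s_N=\frac ut\,(LF_N)\,\Omega.
\end{equation}

The point $P$ lies on one such branch, with coordinate $u_0\in\sqrt p\,W'$. As before, the endomorphisms of $E_P$ are defined over $W'$. The vector $\xi=a\Omega+(bz/2u_0)\,\partial\Omega$ is integral, because $b^2/D(z)\in W$. Extend it to a horizontal section $\xi(u)$. This is a divided power series in $u-u_0$ with integral coefficients, and it converges on $\sqrt p\,W'$. Put $T_N(u)=\pr{s_N}{\xi(u)}$, so that $T_N(u_0)=S_N$.

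By (C2) and \eqref{eq:xi}, $\xi(0)/i\delta$ is a rational multiple of the crystalline class of an endomorphism of the special fibre. As $i\delta\in W[1/p]$, the vector $\xi(0)$ is defined over $W$, and $\xi(0)=\varepsilon p^{-1}\phi\xi(0)$. Apply \eqref{eq:sN} over $W((u))^\wedge$ with $u^\sigma=u^p$. Both sides are defined over $W[[u]]$, so we may set $u=0$. As in \eqref{eq:end}, we obtain
\begin{equation}\label{eq:T0}
T_{pN}(0)\equiv\varepsilon\,p\,T_N(0)^\sigma\pmod{p^\mu c_N}.
\end{equation}

Next, $\pr\Omega{\xi(u)}$ vanishes at $u_0$, so it is a $W'$-linear combination of the $(u-u_0)^j/j!$ with $j\ge1$. Also $(u/t)LF_N\in c_Nu\,W[[u]]$, and
\[
\int_0^{u_0}u^l\,\frac{(u-u_0)^j}{j!}\,du=\pm\,l!\,\frac{u_0^{l+j+1}}{(l+j+1)!}.
\]
By \eqref{eq:ds}, $S_N-T_N(0)$ is therefore $c_N$ times a convergent $W'$-linear combination of the $u_0^m/m!$ with $m\ge3$. Since $p\ge5$, these have valuation at least $\frac32$. But $S_N-T_N(0)\in W$, so $S_N\equiv T_N(0)\pmod{p^2c_N}$. Substituting this in \eqref{eq:T0}, for both $N$ and $pN$, gives $S_{pN}\equiv\varepsilon pS_N^\sigma\pmod{p^\mu c_N}$.

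Finally, in the rational case $i\delta\in\Q\sqrt{-d}$, so $\varepsilon=\big(\frac{-d}p\big)$. \qed

\subsection{Proof of Theorem~\ref{thm:cm}}

On $\cH_P[1/p]$ put $\psi=p^{n-1}\phi^{-1}$, so that $\pr{\phi s}\xi=\pr s{\psi\xi}^\sigma$. Since $\Phi(z,z)\in\Mat_n(\Z_p)$, the map $\psi$ preserves the $\Z_p$-span of the $\theta^i\Omega$. For $\xi$ in this span, \eqref{eq:sN} gives
\begin{equation}\label{eq:psi}
\pr{s_{pN}}\xi\equiv\pr{s_N}{\psi\xi}\pmod{(pN)^\mu}.
\end{equation}
Recall that $\pr{s_N}\Omega=F_N(z)$. Let $h_+\in\underline\omega$ and $h_-$ be primitive generators of the two eigenlines of $K$ in $H$. The $\sigma$-linear map $\phi$ commutes with $K$. So it preserves these lines if $p$ splits, and exchanges them if $p$ is inert. We know that $\phi h_+\in pH$ and that $\det\phi$ has valuation $1$. Hence $\phi h_+/p$ and $\phi h_-$ are both primitive.

If $p$ splits, it follows that $\psi\Omega=\gamma\Omega$ with $\gamma\in\Z_p^\times$, and \eqref{eq:psi} gives the result.

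If $p$ is inert, then $\psi\Omega$ is a unit multiple of $p^{n-1}h_-^{n-1}$. This gives the first congruence. Moreover $\psi^2\Omega=\gamma'\Omega$ for some $\gamma'$. By \eqref{eq:gram}, the nonzero number $\pr{\psi\Omega}\Omega$ lies in $\Q_p$. So $\pr{\psi^2\Omega}{\psi\Omega}=p^{n-1}\pr{\psi\Omega}\Omega$, which gives $\gamma'=(-p)^{n-1}$. Now apply \eqref{eq:psi} first to $\Omega$, with $pN$ in place of $N$, and then to $p^{1-n}\psi\Omega$. \qed

\section{Hypergeometric operators}\label{sec:hyp}

In the rest of the paper $L$ is of type (Hy), so $A(k)=\prod_i(\alpha_i)_k/k!^n$ and $D=1-t$. Let $\mathcal B$ be the ring of power series $\sum_jg_jm^j$ over $\Z_p$ with
\[
v_p(g_j)\ge\min(j,p-1)\quad\text{and}\quad v_p(g_j)\ge j/4\qquad\text{for all }j.
\]

\begin{lemma}\label{lem:G}
There are $G_0,\dots,G_{p-1}\in\mathcal B$ such that $A(pm+k)=G_k(m)A(m)$ for all integers $m\ge0$ and $0\le k<p$. In particular $F\in\Z_p[[t]]$.
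\end{lemma}

\begin{proof}
For $k<p$ we have $\prod_i(\alpha_i+pm)_k/(1+pm)_k^n\in\Z_p[[pm]]\subset\mathcal B$. So it suffices to construct $G_0$.

For $\alpha\in\Z_p$ define $\alpha'\in\Z_p$ by $p\alpha'-\alpha\in\{0,\dots,p-1\}$. Then $(\alpha)_{pm}=p^m(\alpha')_mU_\alpha(m)$, where $U_\alpha(m)$ is the product of those $\alpha+j$, $0\le j<pm$, that are units. The map $\alpha\mapsto\alpha'$ fixes $1$ and permutes the $\alpha_i$. Hence $G_0=\prod_iU_{\alpha_i}/U_1$.

Expanding $\log(1+pi/(\alpha+j))$ gives
\[
\log\frac{U_\alpha(m)}{U_1(m)}=m\log\frac{U_\alpha(1)}{U_1(1)}+\sum_{l\ge1}\frac{(-1)^{l-1}p^lh_l}l\sum_{0\le i<m}i^l,
\]
where $h_l=\sum(\alpha+j)^{-l}-\sum(1+j)^{-l}$, each sum running over the unit terms with $0\le j<p$. Both sets of terms reduce to $\mathbb F_p^\times$. So $p$ divides $h_l$ and $\log(U_\alpha(1)/U_1(1))$.

The sum $\sum_{i<m}i^l$ is an integer-valued polynomial of degree $l+1$ without constant term. So the coefficients of the $l$th term have valuation at least $l+1-v_p(l)-v_p((l+1)!)$. As $p\ge5$, this is at least $(l+1)/2$. It equals $l+1$ for $l\le p-2$, and it is at least $p-1$ for $l\ge p-1$.

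Thus $\log G_0$ has no constant term, and its $j$th coefficient has valuation at least $\min(j,p-1)$ and at least $j/2$. Consider $(\log G_0)^l/l!$. It satisfies the first bound if $l<p$, and it is divisible by $p^{p-1}$ if $l\ge p$. Its $j$th coefficient vanishes for $j<l$, and otherwise has valuation at least $j/2-l/4\ge j/4$. Hence $G_0\in\mathcal B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for {\rm(Hy)}]
For $0\le i<n$ write
\[
\sum_{k<p}t^k(pm+k)^iG_k(m)=\sum_{j\ge0}g_{ij}(t)\,m^j.
\]
The polynomials $g_{ij}$ have degree less than $p$, are divisible by $p^{\min(j,n)}$, and have valuation at least $j/4$. Lemma~\ref{lem:G} gives the exact identity
\[
\theta^iF_{pN}(t)=\sum_{j\ge0}g_{ij}(t)\,(\theta^jF_N)(t^p).
\]
In $\Z_p[1/(1-t)][\theta]$, divide $\theta^j=Q_jL+\sum_{l<n}\rho_{jl}\theta^l$. Then $Q_j=0$ for $j<n$, and $\rho_{jl}$ is a polynomial of degree at most $j$ in $1/(1-t)$. Define
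\begin{equation}\label{eq:Phihyp}
\Phi_{il}(t)=\sum_{j\ge0}g_{ij}(t)\,\rho_{jl}(t^p)\in R.
\end{equation}
Then $\Phi_{il}\equiv g_{il}\pmod{p^n}$, which gives (F2). The $i$th entry of $\bF_{pN}-\Phi\,\bF_N(t^p)$ is
\[
\sum_{j\ge n}g_{ij}(t)\,(Q_jLF_N)(t^p)\in p^nc_NR.
\]
Since also $A(N)\mid A(pN)$, we obtain \eqref{eq:strong}.

It remains to prove (F1). Put $A_\epsilon(k)=\prod_i(\alpha_i+\epsilon)_k/(1+\epsilon)_k^n$ and $y_\epsilon=\sum_kA_\epsilon(k)t^{k+\epsilon}$. The coefficients of $1,\epsilon,\dots,\epsilon^{n-1}$ in $y_\epsilon$ form a basis of solutions. The recurrence for $A$ relates $G_{k+1}(m)$ to $G_k(m)$, and $G_0(m+1)$ to $G_{p-1}(m)$. These relations hold at all integers $m\ge0$, hence identically in $m$. By induction they give
\[
G_k(m+\epsilon)A_\epsilon(m)=G_0(\epsilon)A_{p\epsilon}(pm+k).
\]
So $\Phi(t)\,\by_\epsilon(t^p)\equiv G_0(\epsilon)\,\by_{p\epsilon}(t)\pmod{\epsilon^n}$. As $G_0(0)=1$, this proves (F1). It also shows that
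\begin{equation}\label{eq:det}
\det\Phi=p^{n(n-1)/2}\big(D(t^p)/D(t)\big)^{n/2}.
\end{equation}
\end{proof}

\subsection{The fibre at $t=1$}

Put $x=t-1$ and $\Psi=\Phi(1+x,1+x^p)$. In this coordinate the system is $x\,d\by/dx=(\sum_lB_lx^l)\by$, with $B_l\in\Mat_n(\Z_p)$. The matrix $B_0$ vanishes outside its last row, and $B_0e_{n-1}=-\frac n2e_{n-1}$. Consequently
\[
\ord Y\ge-n/2,\qquad\ord Y^{-1}\ge0.
\]
The space $\mathcal S$ of solutions in $\Q_p[[x]]$ is isomorphic to $\ker B_0$. It has coordinates $y,\theta y,\dots,\theta^{n-2}y$ at $x=0$.

We use the following form of Christol's transfer theorem \cite[\S\S13.7, 17.2]{Ke}. Suppose that a system of this shape has rational $p$-integral exponents, and an invertible Frobenius structure on an annulus $\rho_0<|x|<1$. Then $Y=Y_1(x)\,x^{C_0}$, where $C_0$ is constant and $Y_1^{\pm1}$ are meromorphic at $0$ and converge for $0<|x|<1$.

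\begin{lemma}\label{lem:one}
We have $\Psi\in\Mat_n(\Z_p[[x]])$ and $\Psi(0)e_{n-1}=0$. The upper left $(n-1)\times(n-1)$ block $\Phi_1$ of $\Psi(0)$ is the matrix of the automorphism $\phi\colon\by\mapsto\Psi(x)\by(x^p)$ of $\mathcal S$. If $\frac{n-1}2\le j\le n-2$, then $p^{j+1}$ divides $\Psi(0)e_j$.
\end{lemma}

\begin{proof}
For $|x|$ close to $1$ we have $|1-t^p|=|x|^p$. Both $\rho_{jl}$ and $\nabla^jI$ are integral polynomials of degree at most $j$ in $1/(1-t)$, while $g_{ij}$ and $h^j/j!$ have valuation at least $j/4$. So $\Phi$ and $\Psi$ converge on an annulus $\rho_0<|x|<1$. By \eqref{eq:det}, $\det\Psi$ is a nonzero constant times a power of $x$. Hence the transfer theorem applies.

Write $Y_1(x)^{-1}\Psi\,Y_1(x^p)=\sum_{m\in\Z}\Xi_mx^m$. The differential equation gives $m\Xi_m=C_0\Xi_m-p\,\Xi_mC_0$, so only finitely many $\Xi_m$ are nonzero. Thus $\Psi\in\Mat_n(\Z_p((x)))$. For any vector $v$ of Laurent series in $x$ we therefore have
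\[
\phi v:=\Psi(x)\,v(x^p)=Y\,C\,(Y^{-1}v)(x^p),\qquad C\text{ constant}.
\]

Call $v$ \emph{negligible} if $\ord Y^{-1}v\ge\frac12$. In that case $\ord\phi v\ge(p-n)/2>0$. The elements of $x\Q_p[[x]]^n$ are negligible. So is $e_{n-1}$, since $Y^{-1}e_{n-1}=DZ$. Thus each $e_j$ differs by a negligible vector from the element of $\mathcal S$ with the same first $n-1$ coordinates at $x=0$. The injective map $\phi$ sends $\mathcal S$ to Laurent series solutions, and these lie in $\mathcal S$ because the exponents of $L$ are nonnegative. This proves all assertions but the last.

Let $\frac{n-1}2\le j\le n-2$, and put $v=D\,\nabla^{n-1-j}(e_{n-1}/D)\in\Z_p((x))^n$. Then $v\equiv\pm e_j\pmod{\Fil^{j+1}}$ and $Y^{-1}v=D\,\theta^{n-1-j}Z$. The entries of $Z$ solve $L$, so $\ord\theta^{n-1}Z\ge-n/2$. Integrating $j$ times gives
\[
\ord\theta^{n-1-j}Z\ge\min(0,\,j-n/2)\ge-\tfrac12.
\]
So $v$ is negligible. By Lemma~\ref{lem:lift}, $\Psi e_j\equiv\pm\phi v\pmod{p^{j+1}}$. Now set $x=0$.
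\end{proof}

\section{Hodge gaps}\label{sec:gap}

Let $z\in\Z_p$, and suppose that $z(1-z)$ is a unit or that $z=1$.
\begin{itemize}
\item If $z\ne1$, put $\Phi_z=\Phi(z,z)$, and $w_j=j$ for $0\le j\le n-1$.
\item If $z=1$, take $\Phi_1$ from Lemma~\ref{lem:one}. Put $w_j=j$ for $0\le j<\frac{n-1}2$, and $w_j=j+1$ for $\frac{n-1}2\le j\le n-2$.
\end{itemize}
Let $\Lambda_z$ be the $\Z_p$-module of row vectors of the corresponding length, with basis $\omega_j$. We identify $\omega_j$ with the operator $\theta^j$ and give it Hodge weight $w_j$. Let $\Lambda_z^{\le k}$ be the span of the $\omega_j$ with $w_j\le k$. Let $\psi$ be right multiplication by $\Phi_z$. By Lemmas~\ref{lem:lift} and~\ref{lem:one},
\begin{equation}\label{eq:div}
\psi\Lambda_z\subset\bigoplus_jp^{w_j}\Z_p\,\omega_j.
\end{equation}
For $\xi\in\Lambda_z$ write $\xi[N]=(\xi F_N)(z)$. Then \eqref{eq:any} gives
\begin{equation}\label{eq:xiN}
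\xi[pN]\equiv(\psi\xi)[N]\pmod{(pN)^n}.
\end{equation}
For $z=1$ we apply \eqref{eq:any} in $\Z_p((x))^\wedge$ and set $x=0$, using Lemma~\ref{lem:one}.

\begin{lemma}\label{lem:gap}
Let $1\le r\le n$. Let $\Lambda\subset\Lambda_z$ be a submodule containing $\omega_0$ such that
\begin{equation}\label{eq:star}
\psi\Lambda\subset\Z_p\,\omega_0+p^r\Lambda.
\end{equation}
Then $F_p(z)\equiv\Tr(\psi|\Lambda)\pmod{p^r}$. If $F_p(z)$ is a unit, then $\psi|\Lambda$ has a unique unit eigenvalue $\gamma$, and $F_{pN}(z)\equiv\gamma F_N(z)\pmod{(pN)^r}$ for all $N$.
\end{lemma}

\begin{proof}
By \eqref{eq:star}, $\psi\omega_0\equiv\Tr(\psi|\Lambda)\,\omega_0\pmod{p^r\Lambda}$. The first claim is then \eqref{eq:xiN} with $N=1$.

Suppose that the trace is a unit. Modulo $p$ the map $\psi$ has rank one. So $\Lambda=\Z_p\xi\oplus\Lambda'$, where $\psi\xi=\gamma\xi$ with $\gamma$ a unit, and $\Lambda'$ is $\psi$-stable. By \eqref{eq:star}, $\xi\in\Z_p\omega_0+p^r\Lambda$. After rescaling $\xi$ we may therefore write $\omega_0=\xi+p^r\eta$ with $\eta\in\Lambda'$. Then
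\[
\psi\Lambda'\subset\Lambda'\cap(\Z_p\xi+p^r\Lambda)=p^r\Lambda'.
\]
By \eqref{eq:xiN} and induction on $v_p(N)$, we get $\eta'[N]\equiv0\pmod{N^r}$ for all $\eta'\in\Lambda'$. Hence
\[
F_{pN}(z)-\gamma F_N(z)\equiv p^r\big((\psi-\gamma)\eta\big)[N]\equiv0\pmod{(pN)^r}.\qedhere
\]
\end{proof}

The \emph{Hodge weights} of a subspace $\mathcal V\subset\Lambda_z[1/p]$ are the jumps of the filtration induced by the $\Lambda_z^{\le k}$. Call a $\psi$-stable subspace \emph{admissible} if $v_p(\det\psi|\mathcal V)$ is the sum of its Hodge weights. This equality of Newton and Hodge numbers is satisfied by crystalline realizations of motives. For $z\ne1$ it holds for the whole space by \eqref{eq:det}. The next theorem is \cite[Conjecture~1]{RRV} for good primes, with $\Lambda_z[1/p]$ in the role of the hypergeometric motive.

\begin{theorem}\label{thm:gap}
Suppose that $\Lambda_z[1/p]$ and a subspace $\mathcal V\ni\omega_0$ are admissible. Let $1\le r\le n$, and suppose that $\mathcal V$ has no Hodge weight strictly between $0$ and $r$. Then $F_p(z)\equiv\Tr(\psi|\mathcal V)\pmod{p^r}$. If this number is a unit, then the unit eigenvalue $\gamma$ of $\psi|\mathcal V$ satisfies
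\[
F_{pN}(z)\equiv\gamma F_N(z)\pmod{(pN)^r}\qquad\text{for all }N\ge1.
\]
\end{theorem}

\begin{proof}
Admissibility of the whole space makes \eqref{eq:div} an equality. Put $\Lambda=\mathcal V\cap\Lambda_z$. Then
\[
\psi\Lambda=\mathcal V\cap\psi\Lambda_z\supset\sum_kp^k(\Lambda\cap\Lambda_z^{\le k}).
\]
Since $\mathcal V$ is admissible, both sides have the same index in $\Lambda$, so they are equal. The gap in the weights now gives \eqref{eq:star}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rrv}]
We verify \eqref{eq:star} directly, with $z=1$ and $r=n-1$.

As $n$ is even, the system at $x=0$ has a solution
\[
\by_*\log x+\sum_{m\ge-n/2}b_mx^m,\qquad b_{-n/2}=e_{n-1},\quad y_*\in\mathcal S.
\]
For $-n/2<m<0$ we have $(m-B_0)b_m=\sum_{l\ge1}B_lb_{m-l}$, and $m-B_0\in\mathrm{GL}_n(\Z_p)$. So these $b_m$ are integral. The equation for $m=0$ is $\by_*|_{x=0}-B_0b_0=\sum_{l\ge1}B_lb_{-l}$. It shows that the $n-1$ coordinates of $y_*$ are integral.

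The first entry of this solution is $y_*\log x$ plus a power series, and its $(n-1)$st derivative begins with $x^{-n/2}$. So $y_*$ begins with a unit multiple of $x^{n/2-1}$. The line $\Q_py_*$ consists of the coefficients of $\log x$ in solutions of $L$, so it is $\phi$-stable. Hence its annihilator $y_*^\perp\subset\Lambda_1$ is $\psi$-stable.

Let $n=4$. Then $\Lambda=y_*^\perp$ has a basis $1,\ \theta^2+\beta\theta$ with $\beta\in\Z_p$. Since $w_2=3$, \eqref{eq:div} gives \eqref{eq:star} with $r=3$.

Let $n=6$ and all $\alpha_i=\frac12$. The involution $\iota y=t^{-1/2}y(1/t)$ preserves the solutions of $L$. On vectors it is $\by\mapsto t^{-1/2}J\,\by(1/t)$, with $J$ constant and $J^2=I$. We claim that $\iota$ commutes with $\phi$ on $\mathcal S$.

The elements of $\mathcal S$ converge for $|x|<1$. By \eqref{eq:taylor}, on an annulus $\rho_0<|x|<1$ the map $\phi$ is given by $\by(t)\mapsto\Phi(t)\by(t^p)$. So $\iota\phi\iota$ is given in the same way by $\Phi^\iota=t^{(p-1)/2}J\Phi(1/t)J$. This matrix satisfies the differential equation in (F1). Hence $\Xi=\Phi^\iota\Phi^{-1}$ satisfies $\theta\Xi=B\Xi-\Xi B$.

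By \eqref{eq:Phihyp} and \eqref{eq:det}, $\Xi$ is meromorphic on the region $|x|>\rho_0$, including $\infty$. As in Lemma~\ref{lem:one}, $Y_1^{-1}\Xi Y_1$ is a Laurent polynomial on the annulus, so $\Xi$ extends meromorphically to $|x|<1$. Thus $\Xi$ is a matrix of rational functions. The operator $L$ is absolutely irreducible, because no $\alpha_i$ is an integer \cite{BH}. So $\Xi$ is a constant scalar $c$, and $\iota\phi\iota=c\,\phi$ on $\mathcal S$. Conjugating again gives $c^2=1$, and taking determinants on the five-dimensional space $\mathcal S$ gives $c^5=1$. Hence $c=1$, as claimed.

On $\Lambda_1$ the involution acts by $\vartheta\mapsto-\vartheta$, where $\vartheta=\theta+\frac14$. So the span of $1,\vartheta^2,\vartheta^4$ is $\psi$-stable. Let $\Lambda$ be its intersection with $y_*^\perp$. At $x=0$ the function $y_*$ vanishes and $\vartheta^2y_*$ is a unit. So $\Lambda$ has a basis $1,\ \vartheta^4+\beta\vartheta^2$ with $\beta\in\Z_p$. Since $w_4=5$, \eqref{eq:div} gives \eqref{eq:star} with $r=5$.

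In both cases Lemma~\ref{lem:gap} gives the congruence. Taking $N=p^{s-1}$ shows that the unit eigenvalue is the stated limit.
\end{proof}

\end{document}
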